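# Quenched universality of the spectral form factor from the slope to the plateau

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix two typical $N\times N$ Wigner matrices $H_1,H_2$ and let $H^s=s_1H_1+s_2H_2$, where only $s\in S^1$ is random. We prove that this one random parameter generates the whole slope-dip-ramp-plateau curve of the spectral form factor, together with its fluctuations. The trace of $e^{-itH^s}$ is asymptotically a complex Gaussian with the universal variance, so beyond the dip the form factor is exponentially distributed. This holds in both symmetry classes, for $N^\epsilon\le t\le N^{1+o(1)}$ with general entries and for all $t\ge N^\epsilon$ with smooth entries. Cipolloni, Erdős and Schröder proved quenched universality for $t\ll N^{1/4}$, before the ramp begins, and conjectured it for $t\ll N$. We also show that a single Wigner matrix yields the same statistics when it is sampled over a time window of diverging length. The proof uses loop equations in a form that remains effective at the Heisenberg time.

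## 1. Introduction

A chaotic quantum system has one Hamiltonian, while the predictions of random matrix theory concern an ensemble. For the spectral form factor the distinction matters, since its value for one matrix fluctuates as much as its mean. Some averaging is needed before the universal curve appears. We show that very little is enough, on all the time scales of the physical picture.

### 1.1. The form factor and the physical picture

The spectral form factor of a Hermitian $N\times N$ matrix $H$ is
$$\mathrm{SFF}_H(t):=\big|N^{-1}\operatorname{Tr}e^{-itH}\big|^2 .$$
Let $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$ be the semicircle density and $\hat\rho(t)=J_1(2t)/t$ its Fourier transform. We write $\beta=1$ for real symmetric and $\beta=2$ for complex Hermitian matrices. The form factors of the corresponding sine processes are [19, (6.2.17), (7.2.46)]
$$K_2(x)=\min\{x,1\},\qquad K_1(x)=\begin{cases}2x-x\log(1+2x),&0\le x\le1,\\ 2-x\log\frac{2x+1}{2x-1},&x\ge 1.\end{cases}$$
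The Heisenberg time at energy $E$ is $2\pi N\rho(E)$. Accordingly we set
$$\sigma_t(E):=N\rho(E)K_\beta\Big(\frac t{2\pi N\rho(E)}\Big),\qquad V(t):=\int_{-2}^2\sigma_t(E)\,dE. \tag{1.1}$$
Then $V(t)\approx 4t/(\pi\beta)$ for $t\ll N$, which is the *ramp*, and $V(t)\approx N$ for $t\gg N$, which is the *plateau*.

Physics makes three predictions.

1. The mean of $\mathrm{SFF}(t)$ is $\hat\rho(t)^2+V(t)/N^2$, see [4]. The first term is the *slope*, and the two terms cross at the *dip* $t\sim\sqrt N$.
2. The trace of $e^{-itH}$ is a complex Gaussian. Beyond the dip the form factor is therefore exponentially distributed and does not self-average [20, 15].
3. The ensemble average can be replaced by a much smaller one, over a window of times [20, 12] or over one coupling constant.

To test the last possibility, Gharibyan, Pattison, Shenker and Wells introduced the *monoparametric ensemble* $s_1H_1+s_2H_2$, with $H_1,H_2$ frozen; see the accounts in [5, 6].

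### 1.2. Our results

We prove all three predictions for Wigner matrices.

**(a)** For a typical frozen pair $(H_1,H_2)$, the law of $\operatorname{Tr}e^{-itH^s}$ with respect to $s$ alone is asymptotically complex Gaussian, with mean $N\hat\rho(t)$ and variance $V(t)$ (Theorem 2.4).

**(b)** For one typical Wigner matrix, sampling $t$ from any window of diverging length gives the same law (Theorem 2.5).

For general entries, including discrete ones, these results cover the slope, the dip, the ramp, the crossover at $t\sim N$ and the beginning of the plateau. For smooth entries there is no upper bound on $t$. The main step is a statement about deterministic Hamiltonians: any matrix whose spectrum is close to the semicircle quantiles acquires these statistics after a weak Gaussian perturbation (Proposition 3.1).

### 1.3. Earlier mathematical work

The closest work is that of Cipolloni, Erdős and Schröder [5]. They computed the mean of the form factor of a Wigner matrix for $t\ll N^{5/11}$ and its variance for $t\ll N^{5/17}$. For the monoparametric ensemble they proved concentration of the $s$-average for $t\ll N^{1/4}$. All these times precede the dip. On numerical grounds they conjectured that universality and Gaussianity persist for all $t\ll N$ [5, Remarks 2.10, 2.11]. For the Gaussian and Laguerre unitary ensembles the mean was analysed by Forrester [11] through exact identities.

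*Resolvent expansions.* Time $t$ probes the spectrum on the scale $1/t$, so these expansions proceed in powers of $t/N$. They give precise covariances on mesoscopic scales, as in the work of He and Knowles [13], but they lose their small parameter at the Heisenberg time.

*Microscopic methods.* Dyson Brownian motion gives universality of local statistics, including quenched universality of gaps in the monoparametric ensemble [6]. At $t\sim N$, however, the trace is a sum of $N$ local contributions of order one whose total is only $\sqrt N$. Local universality does not control this cancellation. Landon and Sosoe [16] proved variance bounds for rough test functions supported in the bulk, for smooth entries. These bounds capture the cancellation up to a small power, but they do not give the asymptotic variance or the law at high frequency.

### 1.4. Summary of the method

We first show that after a weak Gaussian perturbation the eigenvalue density, relative to the Gaussian ensemble, has a small logarithmic gradient. This is a pointwise analogue of the Dirichlet form bounds of [9], and we derive it from Wang's Harnack inequality [22]. The loop equations then hold with a small error.

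The central step, Lemma 4.2, shows that an oscillating sum over an energy window is almost uncorrelated with the distant eigenvalues. It has two mechanisms.

- Below the local Heisenberg time we insert the unimodular ratio $\det(\bar w-H)/\det(w-H)$ into the loop equation. The equation becomes linear, and its adjoint has an explicit decaying solution. That ratios of characteristic polynomials linearise the loop equations is known, see Desrosiers and Liu [8] and Bourgade and Huang [3].
- Near and above the local Heisenberg time we follow the logarithmic fluctuations of the eigenvalue positions from scale to scale, in the spirit of McBryan and Spencer [18]. These fluctuations were used to suppress high frequencies in [16].

The variance is then a local quantity, which we identify by Maurey's convexity argument [17]. The Gaussian component is removed by the reverse heat flow [7] or by a self-improving four moment comparison, in the tradition of [21, 14].

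### Notation

We write $X\lesssim Y$ if $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$. An event holds *with very high probability* if for every $D$ it fails with probability at most $N^{-D}$ for large $N$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\xi>0$ we have $|X|\le N^\xi Y$ with very high probability. Whenever we take the expectation of such a bound, $X$ has polynomially bounded second moment, so the exceptional event contributes $O(N^{-D})$. The quantiles $\gamma_j$ are defined by $\int_{-2}^{\gamma_j}\rho=j/N$, and $|x|$ is the Euclidean norm. Throughout,
$$T:=\min\{t,N\}.$$

## 2. Statement of the results

**Definition 2.1.** A *Wigner matrix* is a real symmetric or complex Hermitian matrix whose entries $h_{ij}$, $i\le j$, are independent and centred, with $\mathbf E|h_{ij}|^2=1/N$ for $i<j$, $\mathbf Eh_{ii}^2=2/(\beta N)$, and $\mathbf E|\sqrt Nh_{ij}|^q\le C_q$ for all $q$. If $\beta=2$ we also require $\mathbf Eh_{ij}^2=0$ for $i<j$. The matrix is *smooth* if each $\sqrt Nh_{ij}$ has a density $\varpi$, on $\mathbf R$ or $\mathbf C$ as appropriate, with
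$$|\partial^m\varpi(x)|\le C_m(1+|x|)^{C_m}\varpi(x)$$
for every multi-index $m$. The letter $W$ denotes a Gaussian Wigner matrix, that is, a GOE or GUE matrix.

**Definition 2.2.** Let $H_1,H_2$ be independent Wigner matrices of the same symmetry class. The *monoparametric ensemble* is $H^s:=s_1H_1+s_2H_2$, where $s\in S^1$ is independent of $H_1,H_2$ and has an $N$-independent square integrable density. We write $\mathbf E_s$ for the expectation over $s$ and $\mathbf E_H$ for the expectation over the matrices.

### 2.1. Central limit theorem for the trace of the propagator

Put
$$\zeta_t(H):=\frac{\operatorname{Tr}e^{-itH}-N\hat\rho(t)}{\sqrt{V(t)}} .$$
Let $\Gamma_t(u)$, $u\in\mathbf R$, be the centred complex Gaussian process with
$$\mathbf E\,\Gamma_t(u)\Gamma_t(u')=0,\qquad \mathbf E\,\Gamma_t(u)\overline{\Gamma_t(u')}=\frac1{V(t)}\int e^{-i(u-u')E}\sigma_t(E)\,dE. \tag{2.1}$$
The function $K_\beta(x)\sim\min\{x,1\}$ is Lipschitz and nondecreasing, and $K_\beta(x)/x$ is nonincreasing. Hence
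$$V(t)\sim T,\qquad 1\le V(t+u)/V(t)\le1+u/t\quad(u\ge0). \tag{2.2}$$
Moreover $\sigma_t\lesssim T$ is unimodal, so the covariance in (2.1) is $O(1/(1+|u-u'|))$.

A *monomial* of degree $P$ at time $t$, with shifts $u_1,\dots,u_P$, is a function
$$M(H)=\prod_{b=1}^P\zeta_{t+u_b}(H)^{\#},$$
where each $\#$ means that the factor may be conjugated. Its Gaussian value is $\langle M\rangle:=\mathbf E\prod_b\Gamma_t(u_b)^{\#}$.

**Theorem 2.3.** *For every $\epsilon>0$ and $P\in\mathbf N$ there is $c>0$ such that the following holds for large $N$. Let $M,M'$ be monomials of degree at most $P$ at times $t,t'\ge N^\epsilon$, with shifts in $[0,N^c]$. Assume that $t,t'\le N^{1+c}$ or that $H_1,H_2$ are smooth. Then for all deterministic $s,s'\in S^1$ with $1-\langle s,s'\rangle^2\ge N^{-c}$,*
$$\big|\mathbf E_HM(H^s)M'(H^{s'})-\langle M\rangle\langle M'\rangle\big|\le N^{-c}. \tag{2.3}$$

Taking $M'=1$ and $s=(1,0)$ gives the central limit theorem for a single Wigner matrix. Times below $N^\epsilon$, for small $\epsilon$, are covered by [5, Theorem 2.5].

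### 2.2. The form factor of the monoparametric ensemble

**Theorem 2.4 (Quenched universality).** *Fix $\epsilon>0$ and integers $p,q\ge0$. There is $c>0$ such that the following holds for large $N$. Let $t\ge N^\epsilon$, and assume that $t\le N^{1+c}$ or that $H_1,H_2$ are smooth. Then*
$$\mathbf E_H\Big|\mathbf E_s\,\zeta_t(H^s)^p\,\overline{\zeta_t(H^s)}^{\,q}-p!\,\delta_{pq}\Big|^2\le N^{-c}. \tag{2.4}$$
*With probability at least $1-N^{-c}$ over $(H_1,H_2)$,*
$$\begin{aligned}\mathbf E_s\,\mathrm{SFF}_{H^s}(t)&=\Big(\hat\rho(t)^2+\frac{V(t)}{N^2}\Big)\big(1+O(N^{-c})\big),\\ \mathbf{Var}_s\,\mathrm{SFF}_{H^s}(t)&=\Big(\frac{2\hat\rho(t)^2V(t)}{N^2}+\frac{V(t)^2}{N^4}\Big)\big(1+O(N^{-c})\big).\end{aligned} \tag{2.5}$$
*Finally, let $t/\sqrt N\to\infty$, and assume that $t\le N^{1+o(1)}$ or that $H_1,H_2$ are smooth. Then, in probability over $(H_1,H_2)$,*
$$\sup_{x\ge0}\Big|\mathbf P_s\Big(\frac{N^2\,\mathrm{SFF}_{H^s}(t)}{V(t)}>x\Big)-e^{-x}\Big|\to0. \tag{2.6}$$

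### 2.3. Sampling in time

**Theorem 2.5 (Ergodicity for a single matrix).** *Fix $\epsilon>0$ and integers $p,q\ge0$. There is $c>0$ such that the following holds. Let $H$ be a Wigner matrix, $t\ge N^\epsilon$ and $L\ge2$. Assume that $t+L\le N^{1+c}$ or that $H$ is smooth. Then*
$$\mathbf E\Big|\frac1L\int_t^{t+L}\zeta_u(H)^p\,\overline{\zeta_u(H)}^{\,q}\,du-p!\,\delta_{pq}\Big|^2\lesssim N^{-c}+\frac{\log L}{L}.$$

The condition $L\to\infty$ is necessary for the time average to concentrate. For bounded $L$, Theorem 2.3 shows that the average of $|\zeta_u|^2$ has variance bounded away from zero.

### 2.4. Extensions and limitations

The proof of Theorem 2.4 uses only that two independent copies of $s$ are rarely almost parallel. It therefore also applies when $s$ is uniform on an arc of length $N^{-c'}$, for small $c'$. With errors $o(1)$ it applies to every fixed law without atoms.

Our exponent $c$ depends on the order of the moment and is not optimised. It is conjectured in [5] that the residual fluctuation of $\mathbf E_s\mathrm{SFF}(t)$ has relative size $t^{-1/4}$ on the ramp. We prove that it is polynomially small, but we do not obtain this exponent. For entries that are not smooth we do not treat times beyond $N^{1+c}$.

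**Outline.** Section 3 derives the three theorems from Proposition 3.1. Section 4 uses loop equations to localise correlations in energy. Section 5 computes the local terms and completes the proof of Proposition 3.1.

## 3. Reduction to weak Gaussian noise

Call a deterministic matrix $A$ of symmetry class $\beta$ *$\delta$-regular* if its ordered eigenvalues $\alpha_j$ satisfy
$$\sum_j(\alpha_j-\gamma_j)^2\le N^{-1+\delta}.$$

**Proposition 3.1.** *For every $\epsilon>0$ and $P\in\mathbf N$ there is $\delta>0$ such that the following holds for large $N$. Let $A$ be $\delta$-regular and $N^{-\delta}\le\tau\le1/2$. Let $M$ be a monomial of degree at most $P$ at any time $t\ge N^\epsilon$, with shifts in $[0,N^\delta]$. Then*
$$\big|\mathbf E\,M\big(\sqrt{1-\tau}\,A+\sqrt\tau\,W\big)-\langle M\rangle\big|\le N^{-\delta}.$$

### 3.1. Proof of Theorem 2.3

We use rigidity and delocalisation [10, 1]. The eigenvalues and normalised eigenvectors of a Wigner matrix satisfy
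$$|\lambda_j-\gamma_j|\prec N^{-2/3}\min\{j,N+1-j\}^{-1/3},\qquad \|\mathbf u_j\|_\infty\prec N^{-1/2}. \tag{3.1}$$
By the spectral decomposition, the entries of $(H-z)^{-1}$ are then $O_\prec(1+(N|\Im z|)^{-1})$, simultaneously in $z$. They are $O_\prec(1)$ for $|\Re z|\ge2+N^{-1/2}$.

Take $\delta\le1/10$ from Proposition 3.1, applied with degree $2P$, and put
$$\tau=N^{-\delta/2},\qquad \varrho=\tau^{1/8},\qquad c=\delta/100.$$
For a pair of matrices $X=(X_1,X_2)$ write $X^s=s_1X_1+s_2X_2$ and
$$\mathcal F(X):=M(X^s)M'(X^{s'})-\langle M\rangle\langle M'\rangle .$$
Always $|\mathcal F|\le N^C$. A pair is *elementary* if it has just one nonzero entry, up to Hermitian symmetry, and this entry has modulus at most $\varrho$. Let $\mathcal V_r$ be the set of sums of at most $r$ elementary pairs.

**Step 1: pairs with a Gaussian component.** Let $\widetilde H_l=\sqrt{1-\tau}X_l+\sqrt\tau W_l$ for $l=1,2$, where the $X_l$ are Wigner matrices and all four matrices are independent. We claim that for fixed $r$,
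$$\sup_{\Delta\in\mathcal V_r}|\mathbf E\,\mathcal F(\widetilde H+\Delta)|\lesssim N^{-\delta}. \tag{3.2}$$

First, a Wigner matrix perturbed in $O(1)$ entries by $O(\varrho)$ is $\delta$-regular with very high probability. Indeed, the resolvent bound and a Neumann series exclude eigenvalues with $|\lambda|\ge2+N^{-1/2}$, and interlacing and (3.1) control all but $O(1)$ extreme eigenvalues.

Let $s^\perp$ be a unit vector orthogonal to $s$ with $\langle s^\perp,s'\rangle>0$. The Gaussian matrices $W^s$ and $W^{s^\perp}$ are independent. With $\tau'=\tau(1-\langle s,s'\rangle^2)\ge N^{-\delta}$ we have
$$\widetilde H^{s'}+\Delta^{s'}=\sqrt{1-\tau'}A'+\sqrt{\tau'}\,W^{s^\perp},\qquad A'=\frac{\sqrt{1-\tau}X^{s'}+\sqrt\tau\langle s,s'\rangle W^s+\Delta^{s'}}{\sqrt{1-\tau'}} .$$
The matrix $A'$ is a perturbed Wigner matrix of the kind just discussed. Conditioning on $X_1,X_2,W^s$ fixes both $A'$ and $\widetilde H^s$. Proposition 3.1 then replaces $M'$ by $\langle M'\rangle$, with total error $O(N^{-\delta})(1+\mathbf E|M|)$.

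Next condition on $X_1,X_2$ only, and apply the proposition to $\widetilde H^s+\Delta^s$. It gives $\mathbf EM=\langle M\rangle+O(N^{-\delta})$ and $\mathbf E|M|^2\lesssim1$. This proves (3.2). The proof is unchanged if each $X_l$ is only within $N^{-2}$ of a Wigner matrix in norm, with very high probability.

**Step 2: smooth entries.** This is the reverse heat flow of [7]. Let $\varpi$ be the density of a rescaled entry. Let $e^{u\mathcal G}$ be convolution with the centred Gaussian whose covariance is $u$ times that of $\varpi$. Set
$$\varpi_0=\sum_{j<K}\frac{(-\tau\mathcal G)^j\varpi}{j!}.$$
Differentiating in $\tau$ gives $\|e^{\tau\mathcal G}\varpi_0-\varpi\|_1\lesssim\tau^K\|\mathcal G^K\varpi\|_1\lesssim\tau^K$. The function $\varpi_0$ has mass one, mean zero, and $1-\tau$ times the covariance of $\varpi$.

Since $|\varpi_0-\varpi|\lesssim\tau(1+|x|)^C\varpi$, the negative part of $\varpi_0$ is supported in $|x|\gtrsim\tau^{-1/C}$. All its moments are therefore $O(N^{-D})$ for every $D$. Use the normalised positive part of $\varpi_0$ as the law of the rescaled entry of $\sqrt{1-\tau}X_l$. Then Step 1 applies, and $\widetilde H$ is within $O(N^2\tau^K)$ of $(H_1,H_2)$ in total variation. For large $K$ this gives (2.3), with no upper bound on $t,t'$.

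**Step 3: general entries.** Let $t,t'\le N^{1+c}$. Obtain $X_l$ from $H_l$ by multiplying each entry by an independent variable $R$, which equals $(1-\tau)^{-3/2}$ with probability $(1-\tau)^3$ and is zero otherwise. Then $\mathbf ER^2=1$ and $\mathbf ER^3=(1-\tau)^{-3/2}$. So corresponding entries $h$ of $H_l$ and $\tilde h$ of $\widetilde H_l$ have the same moments up to order three, and their moments of order $j\ge4$ differ by $O(\tau N^{-j/2})$.

Replace the entries of $\widetilde H$ by those of $(H_1,H_2)$ one at a time. This produces $O(N^2)$ pairs $H^{(m)}$ of Wigner matrices. Define
$$\mathcal D_r:=\max_m\sup_{\Delta\in\mathcal V_r}|\mathbf E\,\mathcal F(H^{(m)}+\Delta)| .$$
Fix $m$ and $\Delta\in\mathcal V_r$. Let $\phi(v)$ be the expectation of $\mathcal F(H^{(m)}+\Delta)$ when the $m$-th entry of $H^{(m)}$ is set to the deterministic value $v$.

Write each trace as a Cauchy integral over the rectangle with corners $\pm3\pm i/t$, or $\pm3\pm i/t'$. On these contours the resolvent entries are $O_\prec(N^c)$. Since $\varrho N^c$ is a negative power of $N$, this bound survives the changes in $O(1)$ entries, and the resolvent expansion in $v$ converges geometrically. Hence there is a polynomial $\pi$ in $\Re v,\Im v$, of bounded degree, such that
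$$\phi(v)=\pi(v)+O(N^{-3})\qquad(|v|\le2\varrho).$$
Its coefficients are polynomially bounded, and $|h|,|\tilde h|\le\varrho$ with very high probability.

Let $\|\cdot\|$ be the supremum norm on $|v|\le\varrho$. On polynomials of bounded degree, differentiation has norm $O(1/\varrho)$. Thus $\|\mathbf E\pi(\cdot+h)-\pi\|\lesssim N^{-1}\varrho^{-2}\|\pi\|$, which gives
$$\|\pi\|\le2\|\mathbf E\pi(\cdot+h)\|\le2\mathcal D_{r+1}+O(N^{-3}).$$
Moment matching gives $|\mathbf E\pi(h)-\mathbf E\pi(\tilde h)|\lesssim\tau N^{-2}\varrho^{-4}\|\pi\|$. Summing over $m$ and using (3.2), we obtain
$$\mathcal D_r\lesssim N^{-\delta}+\tau^{1/2}\mathcal D_{r+1}.$$
Since $\mathcal D_r\le N^C$ for every $r$, a bounded number of iterations yields $\mathcal D_0\lesssim N^{-\delta}$. This proves (2.3). ∎

### 3.2. Proofs of Theorems 2.4 and 2.5

Let $M=\zeta_t^p\bar\zeta_t^q$, so that $\langle M\rangle=p!\,\delta_{pq}$. Expand the square in (2.4) using two independent parameters $s,s'$. The angle between them has a bounded density, so $1-\langle s,s'\rangle^2<N^{-c}$ has probability $O(N^{-c/2})$. On this event use Cauchy–Schwarz and the bound $\mathbf E_H|M|^2\lesssim1$, which follows from Theorem 2.3. On its complement use (2.3). This proves (2.4), after decreasing $c$.

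We have $\mathrm{SFF}=|\hat\rho(t)+N^{-1}\sqrt{V(t)}\,\zeta_t|^2$. So (2.5) follows from (2.4) with $p,q\le2$ and Markov's inequality. If $t\gg\sqrt N$, then $|\hat\rho(t)|\lesssim t^{-3/2}$ gives $N\hat\rho(t)/\sqrt{V(t)}\to0$. Now (2.6) follows by the method of moments.

For Theorem 2.5, split $[t,t+L]$ into equal intervals of length $L'\le N^c$ with $L'\sim\min\{L,N^c\}$. On each interval apply Theorem 2.3, Wick's formula and the decay of (2.1). The mean square error of the average over that interval is $O(N^{-c}+\log(1+L')/L')$. Minkowski's inequality completes the proof, again with a smaller $c$. ∎

## 4. Loop equations at high frequency

Suppose that Proposition 3.1 fails for every $\delta>0$. Then there is a sequence $N\to\infty$ along which its error is at least $N^{-o(1)}$ and
$$\tau\ge N^{-o(1)},\quad |\alpha-\gamma|^2\le N^{-1+o(1)},\quad u_b\le N^{o(1)},\quad \frac{\log t}{\log N}\to\theta\in[\epsilon,\infty]. \tag{4.1}$$
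It is therefore enough to prove that along any sequence satisfying (4.1) the error is $O(N^{-c})$, where $c>0$ may depend on $\theta$. We fix such a sequence for the rest of the paper. From now on $\lambda$ is the spectrum of $\sqrt{1-\tau}A+\sqrt\tau W$.

### 4.1. The eigenvalue density

Let $\mu$ be the law of the ordered eigenvalues of $W$. Its density is proportional to
$$\prod_{i<j}|x_i-x_j|^\beta e^{-\beta N|x|^2/4}.$$
By [2, Theorem 2.4], for every $\xi>0$ the first bound in (3.1) holds under $\mu$, with a factor $N^\xi$, outside a set of measure $e^{-N^{c(\xi)}}$. Write the law of $\lambda$ as $f\mu$, where $f$ is a smooth positive symmetric function on $\mathbf R^N$.

**Lemma 4.1.** *We have $\|f\|_{L^2(\mu)}\le\exp(N^{o(1)})$, the eigenvalues $\lambda$ satisfy the first bound in (3.1), and*
$$|\nabla\log f(\lambda)|\prec\sqrt N. \tag{4.2}$$
*Moreover $|\nabla\log f(x)|\le N^C(1+|x|)$ for all $x$.*

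*Proof.* Let $q=(1-\tau)^{1/4}$. Let $\mathcal P$ be the Markov operator that sends $x$ to the spectrum of $q\operatorname{diag}(x)+\sqrt{1-q^2}\,W$. It is reversible for $\mu$. If $m(x,y)$ is its symmetric kernel, then $f(x)=\int m(\alpha,y)m(x,y)\,\mu(dy)$.

Shifting the Gaussian matrix and applying Cauchy–Schwarz gives the Harnack inequality
$$(\mathcal P\phi(x))^2\le\mathcal P(\phi^2)(y)\,e^{2N|x-y|^2/\tau}.$$
Divide by the exponential, integrate over $\mu(dy)$ and use Jensen's inequality. This yields
$$\|m(x,\cdot)\|_{L^2(\mu)}\le e^{L(x)},\qquad L(x):=\frac N\tau\int|x-y|^2\mu(dy).$$
Consequently $\|f\|_{L^2(\mu)}\le e^{L(\alpha)}$ and $\log f(x)\le L(\alpha)+L(x)$.

By rigidity under $\mu$, we have $L(x)\le N^{o(1)}(1+N|x-\gamma|^2)$. This proves the $L^2$ bound. Rigidity of $\lambda$ follows from it by Cauchy–Schwarz.

The explicit formula for $f$ is
$$f(x)=\mathrm{const}\cdot e^{-\frac{\beta N(1-\tau)}{4\tau}|x|^2}\int e^{\frac{\beta N\sqrt{1-\tau}}{2\tau}\operatorname{Tr}AU\operatorname{diag}(x)U^*}dU,$$
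with Haar measure on the orthogonal or unitary group. It gives the deterministic gradient bound. It also shows that $\log f+N|x|^2/\tau$ is convex. So for every $v$ with $|v|=N^{-1/2}$,
$$v\cdot\nabla\log f(\lambda)\le L(\alpha)+L(\lambda+v)-\log f(\lambda)+1/\tau .$$
Here $\sup_vL(\lambda+v)\prec1$, and $\mathbf P(f(\lambda)\le e^{-N^\xi})\le e^{-N^\xi}$. This proves (4.2). ∎

Put $\mathcal N:=\sum_j\delta_{\lambda_j}-N\rho\,dx$. By rigidity, simultaneously for all $h$,
$$\Big|\int h\,d\mathcal N\Big|\prec\|h'\|_{L^1}. \tag{4.3}$$
Our basic observables are
$$Z(g):=\int g(x)e^{-itx}\,\mathcal N(dx),\qquad S(z):=\sum_j\frac1{z-\lambda_j}-\frac{Nz}2 .$$
Write $S=S_0+\widetilde S$, where $\widetilde S(z)=\int(z-x)^{-1}\mathcal N(dx)$. Let $k(z)^2:=N^2(4-z^2)/4$, with $k(E)=\pi N\rho(E)$ for $|E|<2$. Thus the local Heisenberg time is $2k(E)$. We have
$$S_0^2=-k^2,\qquad S_0(E\pm i0)=\mp ik(E),\qquad |\widetilde S^{(j)}(z)|\prec|\Im z|^{-j-1}. \tag{4.4}$$

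Define
$$D_z:=\sum_j\frac{1}{z-\lambda_j}\,\partial_{\lambda_j},\qquad \mathcal E(z):=D_z\log f .$$
Integration by parts along the vector field $\Psi/(z-\lambda_j)$, for symmetric $\Psi$, gives the *loop equation*
$$\mathbf E\Big[\Big(S^2+k^2+\big(1-\tfrac2\beta\big)\big(S'+\tfrac N2\big)\Big)(z)\,\Psi+\tfrac2\beta\big(D_z+\mathcal E(z)\big)\Psi\Big]=0. \tag{4.5}$$
There are no boundary terms, because the symmetrised density is locally Lipschitz on $\mathbf R^N$. With $S[z,w]:=(S(z)-S(w))/(z-w)$, we also have
$$D_z\sum_j\log(w-\lambda_j)=S[z,w]+N/2. \tag{4.6}$$

A *window* is a closed interval $I\subset(-2,2)$ whose distance $\kappa$ from $\{\pm2\}$ and length $r$ satisfy $\kappa\ge N^{-3/5}$ and $r\le\kappa/100$. On a window $k(E)$ varies by less than one percent, and in estimates we denote any of its values by $k$. We have
$$k\sim N\sqrt\kappa,\qquad k\kappa\gtrsim1,\qquad |\partial_E^jk|\lesssim k\kappa^{-j}.$$
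Put $n_I:=r\min\{t,k\}$.

If $kr\gtrsim1$, then (4.3) gives $\sum_jr^2/(r+\operatorname{dist}(\lambda_j,I))^2\prec kr$. By Cauchy–Schwarz, (4.2) and $Nr\lesssim k$, it follows that simultaneously for all $y\neq0$,
$$\int_I\sum_j\frac{|\partial_j\log f|}{|E+iy-\lambda_j|}\,dE\prec\sqrt{Nkr}\,\log(2+r/|y|)\lesssim k\log(2+r/|y|). \tag{4.7}$$

Let $\mathcal C(I)$ be the set of $g\in C^2(\mathbf R)$ supported in $I$ with $\|g^{(j)}\|_\infty\le r^{-j}$ for $j\le2$. For $\nu\in[1/2,1]$ consider the statement
$$\mathbf A(\nu):\qquad Z(g)\prec(1+n_I)^\nu\quad\text{uniformly in windows $I$ and }g\in\mathcal C(I).$$
The statement $\mathbf A(1)$ holds by (4.3) if $t\le k$, and by counting eigenvalues if $t\ge k$.

Smooth random weights may be inserted into $\mathbf A(\nu)$, since it implies
$$\sup\big\{|Z(g\phi)|:\ \|\phi^{(j)}\|_{L^\infty(I)}\le r^{-j},\ j\le4\big\}\prec(1+n_I)^\nu. \tag{4.8}$$
To see this, extend $\phi$ to a $2r$-periodic function with comparable bounds. Its Fourier coefficients are $O((1+|l|)^{-4})$, and $ge^{i\pi lx/r}$ is $O(1+l^2)$ times an element of $\mathcal C(I)$. Use a union bound for $|l|\le N$ and $|Z(h)|\le2N\|h\|_\infty$ for the other modes.

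Finally, for $g\in\mathcal C(I)$,
$$\int g(E)e^{-itE}\widetilde S(E+i0)\,dE=-2\pi iZ(g)+O_\prec(1). \tag{4.9}$$
Indeed, the error equals $\int ge^{-itE}\widetilde S(E-i0)\,dE$. Apply Stokes' formula in the lower half-plane, where $|e^{-itz}|\le1$, using the extension $g(E)+iyg'(E)$ cut off at $|y|\sim r$. Its $\bar\partial$-derivative is $O(|y|/r^2)$ on a set of area $O(r^2)$, so (4.4) gives the claim.

### 4.2. Decoupling from distant eigenvalues

**Lemma 4.2.** *Assume $\mathbf A(\nu)$. Let $I$ be a window of length $r$ with $n=n_I\gtrsim1$, and let $g\in\mathcal C(I)$. Let $F$ be a symmetric $C^1$ function of $\lambda$ with $|F|+|\nabla F|/t\le N^C$. Suppose that $\partial_jF=0$ whenever $\operatorname{dist}(\lambda_j,I)\le r$. Then*
$$|\mathbf E\,Z(g)F|\prec n^{\nu-1/8}(1+\mathbf E\,\Xi),\qquad \Xi:=|F|+\frac r{t+k}\sup_{\operatorname{dist}(\Re z,I)\le r/2}|D_zF| .$$

*Proof.* Either $t\le1.9k$ throughout $I$, or $t\ge1.8k$ throughout $I$.

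**Case 1: $t\le1.9k$.** For $y>0$ put $z=E-iy$, $w=E+iy$ and
$$\Phi(E,y):=e^{-N(z^2-w^2)/4}\prod_j\frac{z-\lambda_j}{w-\lambda_j}.$$
Then $|\Phi|=1$. With $\partial_z=\frac12(\partial_E+i\partial_y)$, and using (4.6),
$$\partial_z\Phi=S(z)\Phi,\qquad \partial_E\Phi=(S(z)-S(w))\Phi,\qquad D_z\Phi=(S'(z)-S[z,w])\Phi .$$
So (4.5) with $\Psi=F\Phi$ becomes the linear equation
$$\mathbf E[F\mathcal L\Phi]=-\tfrac2\beta\mathbf E\big[\Phi\,(D_zF+\mathcal E(z)F)\big],\qquad \mathcal L:=\partial_z^2+k(z)^2+\big(\tfrac12-\tfrac1\beta\big)N+\frac{\partial_E}{i\beta y}. \tag{4.10}$$

We test it against $\psi:=g(E)e^{-itE}G(E,y)$, where
$$G(E,y):=\int_0^\infty e^{-x}e^{-(p-t)y}\,dx,\qquad p=p(E,x):=2k(E)\coth\frac{\beta k(E)x}{2t}.$$
This function satisfies $G(E,0)=1$ and
$$(\partial_y-t)^2G=\Big(4k(E)^2+\frac{4t}{\beta y}\Big)G. \tag{4.11}$$
To verify (4.11), change variables to get
$$e^{-ty}G=\int_{2k}^\infty e^{-py}U'(p)\,dp,\qquad U(p)=\Big(\frac{p-2k}{p+2k}\Big)^{t/(\beta k)}.$$
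Then use $(p^2-4k^2)U'=4tU/\beta$ and integrate by parts.

Since $p\ge2k$, we have $p-t\ge p/20$. Also $|\partial_E^jp|\lesssim p\kappa^{-j}$ for $j\le2$. Hence
$$|\partial_E^j\partial_y^lG|\lesssim\kappa^{-j}y^{-l}e^{-ky/20}\qquad(j\le2,\ l\le1).$$
In addition, $\partial_yG=O_N(y^{-1/2})$ as $y\to0$, because $\int e^{-x}p^{1/2}dx<\infty$.

Let $\mathcal L^\top$ be the formal transpose of $\mathcal L$. By (4.11), every term of $\mathcal L^\top\psi$ that does not cancel contains either an $E$-derivative of $gG$ or the factor
$$k(z)^2-k(E)^2+O(N)=O\big(N^2(y+y^2)+N\big).$$
Using $N^2/k\sim k/\kappa$ and $kr\gtrsim1$, we obtain
$$|\mathcal L^\top\psi|\lesssim\frac{e^{-ky/40}}{ry}.$$
In the same way, $\Phi_0:=e^{-2k(E)y}$ satisfies $|\mathcal L\Phi_0|\lesssim(k/\kappa)e^{-ky}$, so $\iint|\psi\mathcal L\Phi_0|\lesssim1$.

Put $X=\Phi-\Phi_0$. We have $|X|\le2$, and $\int_I|X|\,dE\lesssim Ny\log(1/y)$ for $y\le N^{-10}$. Thus $\iint|X\mathcal L^\top\psi|\lesssim\log N$. Green's formula on $\{y>\eta\}$ now gives
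$$\iint_{y>\eta}\psi\,\mathcal L\Phi=-\frac i2\int\big(\psi\,\partial_zX-X\,\partial_z\psi\big)\Big|_{y=\eta}dE+O(\log N). \tag{4.12}$$

Let $\eta\to0$. The term $X\partial_z\psi$ vanishes in the limit, and $\partial_z\Phi_0\to-ik=S_0(E+i0)$. The singular part of $e^{-iNEy}\partial_z\Phi$ is
$$\sum_j\frac1{w-\lambda_j}\prod_{l\ne j}\frac{z-\lambda_l}{w-\lambda_l}.$$
As a function of $E$ it is analytic in the upper half-plane. There it is bounded by $N/\Im E$, and it tends to $\sum_j(E-\lambda_j)^{-1}$ as $y\to0$. By Stokes' formula, $\partial_z\Phi\to S(E+i0)$ against $C^2$ test functions, with a bound that is uniform in $\lambda$. By (4.9), the boundary term in (4.12) therefore tends to $-\pi Z(g)+O_\prec(1)$.

Multiply (4.12) by $F$, take expectations, and use (4.10) and (4.7). This gives
$$|\mathbf EZ(g)F|\prec1+\mathbf E|F|+\mathbf E\int_0^\infty\!\!\int_Ie^{-ky/20}\big(|D_zF|+|\mathcal E(z)F|\big)\,dE\,dy\prec1+\mathbf E\,\Xi .$$

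**Case 2: $t\ge1.8k$.** Now $n\sim kr$. We may assume that $n$ is large, since otherwise $\mathbf A(1)$ suffices. Put $y_0=r/\sqrt n$. For $y\in[y_0,r]$ let $z=E+iy$ and $z_0=E+iy_0$, and define
$$\Omega(E,y):=\exp\Big(-2i\int_{y_0}^y\Re\widetilde S(E+iv)\,dv\Big),\qquad G(E,y):=\exp\Big(-\int_{y_0}^yB(E,v)\,dv\Big),$$
$$B(E,y):=\frac2\beta\Big(\frac t{k(E)y}+\frac1y-\frac2{y+y_0}\Big).$$
Let $\mathfrak b:=\frac{15}{16}\min_I\frac2\beta(t/k-1)$. Then $\mathfrak b\ge3/4$, $\mathfrak b\sim t/k$ and $B\ge\frac{16}{15}\mathfrak b/y$. It follows that
$$|\partial_E^jG|\lesssim\kappa^{-j}(y_0/y)^{\mathfrak b}.$$
We study
$$U(y):=\mathbf E\sum_i\Pi(\lambda_i,y),\qquad \Pi(E,y):=g(E)e^{-itE}G\,\Omega\,F.$$
The centring term in $Z(g)$ is $O(k/t)=O(1)$, so $U(y_0)=\mathbf EZ(g)F+O(\mathbf E|F|)$. Furthermore,
$$U'(y)=-\mathbf E\sum_i\Big[\big(B+i\widetilde S(z)+i\widetilde S(\bar z)\big)\Pi\Big]_{E=\lambda_i}. \tag{4.13}$$

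Put $h=\Pi/(2S_0(z))$, and integrate by parts along the vector field whose $j$-th component is $\sum_ih(\lambda_i,y)/(\lambda_i+iy-\lambda_j)$. Compared with (4.5), differentiation through $E=\lambda_i$ produces two additional terms:
$$\mathbf E\sum_i\Big[\Big(2S_0\widetilde S+\widetilde S^2+\big(1-\tfrac2\beta\big)\big(S'+\tfrac N2\big)\Big)(z)\,h+\frac2\beta\Big(D_zh+\mathcal E(z)h+\frac{\partial_Eh}{iy}+\frac h{y^2}\Big)\Big]_{E=\lambda_i}=0. \tag{4.14}$$
Here $D_z$ acts at fixed $E$. We have $S_0(z)=-ik(E)(1+O(y/\kappa))$. By (4.6) and (4.4),
$$\begin{aligned}D_z\log\Omega&=S[z,\bar z]-S[z,z]+S[z,z_0]-S[z,\bar z_0]\\&=-\frac{k(E)}y+\frac{2k(E)}{y+y_0}+O_\prec\Big(\frac k\kappa+\frac1{yy_0}\Big).\end{aligned}$$
The factor $e^{-itE}$ contributes $-th/y$ to $\partial_Eh/(iy)$. These explicit terms add up to $-kBh$ in (4.14). So (4.14) allows us to replace $\widetilde S(z)\Pi$ by $\frac i2B\Pi$, up to the errors listed below.

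The same replacement holds for $\widetilde S(\bar z)\Pi$, because $S_0$ and all the explicit terms change sign. Thus $B$ cancels in (4.13). Using also $\partial_E\log\Omega\prec1/y_0$, we are left with
$$U'(y)=\mathbf E\sum_ig(\lambda_i)e^{-it\lambda_i}\Big[RF+\sum_{z'\in\{z,\bar z\}}\frac{iG\Omega\,(D_{z'}F+\mathcal E(z')F)}{\beta S_0(z')}\Big]_{E=\lambda_i}+O_\prec\Big(\frac{1+\mathbf E|F|}y\Big). \tag{4.15}$$
The last error comes from $g'$ and is estimated by counting the eigenvalues in $I$. The function $R$ collects the other errors. By (4.4) it satisfies, for $j\le4$,
$$|\partial_E^jR|\prec y_0^{-j}\Big(\frac{y_0}y\Big)^{\mathfrak b}\Big(\frac1{kyy_0}+\frac{\mathfrak b}r\Big).$$

Split $g$ by a smooth partition of unity into $O(\sqrt n)$ pieces, supported in windows $J\subset I$ of length $\sim y_0$. Then $n_J\sim\sqrt n$. By (4.8), the sum over one piece is $O_\prec(n^{\nu/2})$ against any weight of size one that is smooth on the scale $y_0$. The centring again costs $O(1)$.

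By the definition of $\Xi$ and Cauchy's estimates, $D_{z'}F/S_0$ is such a weight, of size $\mathfrak b\,\Xi/r$. On $J$, the function $\mathcal E(z')/S_0$ is such a weight, of size
$$\frac1k\sum_j\frac{|\partial_j\log f|}{y_0+\operatorname{dist}(\lambda_j,J)} .$$
By (4.7), the average of this size over $J$ is $O_\prec(1/r)$. Estimating $U(r)$ in the same way and integrating (4.15), we get
$$|U(y_0)|\prec(1+\mathbf E\,\Xi)\Big(1+n^{\frac{1+\nu}2}\Big[\Big(\frac{y_0}r\Big)^{\mathfrak b}+\int_{y_0}^r\Big(\frac{y_0}y\Big)^{\mathfrak b}\Big(\frac1{kyy_0}+\frac{\mathfrak b}r\Big)dy\Big]\Big).$$
The square bracket is $O((y_0/r)^{3/4}+1/(ky_0))=O(n^{-3/8})$, uniformly in $\mathfrak b\ge3/4$. Since $\nu/2+1/8\le\nu-1/8$, the lemma follows.

This estimate needs no upper bound on $t$. On the exceptional events the integrand in (4.15) is at most $N^C(1+|\lambda|)\,\mathfrak b\,(y_0/y)^{\mathfrak b}$, and the integral of $\mathfrak b\,(y_0/y)^{\mathfrak b}$ over $y$ is bounded uniformly in $\mathfrak b$. ∎

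### 4.3. Localisation and square root cancellation

We use Lemma 4.2 in two settings.

1. The set $\mathcal R$ is a window, $\ell=|\mathcal R|$ and $\Lambda=1$.
2. The set $\mathcal R$ is $[-2+1/\Lambda,2-1/\Lambda]$, where $\Lambda$ is a small power of $N$, and $\ell=1/(100\Lambda)$.

In both put $\mathfrak t=\max_{\mathcal R}\min\{t,k\}$. Let $g,g_1,\dots,g_P$ be supported in $\mathcal R$, with $j$-th derivatives $O(\ell^{-j})$ for $j\le2$. Let $Q$ be a product of $d$ factors chosen from $\mathbf Z=(Z(g_b))_b$ and their conjugates.

Fix a smooth $\chi$ supported in $[-1,1]$ with $\sum_l\chi(\cdot-l)=1$, the sum being over the integers. Fix a smooth $\omega$ with $\mathbf 1_{[-5,5]}\le\omega\le\mathbf 1_{[-6,6]}$. For an arbitrary origin $x_0$, put $\chi_{r,l}(x)=\chi((x-x_0)/r-l)$, and define $\omega_{r,l}$ likewise. Set
$$\mathbf Z_{r,l}:=(Z(g_b\omega_{r,l}))_b,\qquad \Sigma_r:=\sum_lZ(g\chi_{r,l})\,Q(\mathbf Z-\mathbf Z_{r,l}).$$
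Thus $\Sigma_r$ is the product $Z(g)Q(\mathbf Z)$ with the interactions at distance $O(r)$ removed.

**Lemma 4.3.** *Assume $\mathbf A(\nu)$. Let $\Lambda/\mathfrak t\le r_0\le r_1\le\ell/100$, with $r_1/r_0$ a power of two. Put $Z_+:=|\mathbf Z|+(\mathfrak tr_1)^\nu$. Then*
$$|\mathbf E\Sigma_{r_0}|\prec\Lambda^C\Big[\sum_r\frac\ell r(\mathfrak tr)^{2\nu-1/8}\,\mathbf EZ_+^{d-1}+\frac\ell{r_1}(\mathfrak tr_1)^{\nu-1/8}\,\mathbf EZ_+^d\Big].$$
*Here $C$ depends only on $d$. The sum runs over $r=2^jr_0<r_1$, $j\ge0$, and is absent if $d=0$.*

*Proof.* By $\mathbf A(\nu)$ we have $|\mathbf Z_{r,l}|\prec(\mathfrak tr)^\nu$. We claim that also
$$\sup_{|\Re z-x_0-lr|\le4r}|D_z(\mathbf Z-\mathbf Z_{r,l})|\prec\Lambda^C\,\frac{t+k}r\,(\mathfrak tr)^\nu. \tag{4.16}$$
Indeed, for $h=g_b(1-\omega_{r,l})$,
$$D_zZ(h)=N\int\frac{(he^{-itx})'\rho}{z-x}\,dx+Z\Big(\frac{h'}{z-\cdot}\Big)-itZ\Big(\frac h{z-\cdot}\Big).$$
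The first term is $O(\Lambda^Ck/r)$ by partial integration. The second is $O_\prec(t/r)$ by (4.3). For the third, split $h$ into $O(\Lambda+\log N)$ pieces, where a piece at distance $r'\gtrsim r$ from $\Re z$ has length $\sim\min\{r',\ell\}$. By (4.8), each piece contributes $O_\prec(t(\mathfrak tr')^\nu/r')$. Since $\nu\le1$, this proves (4.16).

Now write
$$\Sigma_r-\Sigma_{2r}=\sum_{l,l'}Z(g\chi_{r,l}\chi_{2r,l'})\big[Q(\mathbf Z-\mathbf Z_{r,l})-Q(\mathbf Z-\mathbf Z_{2r,l'})\big].$$
There are $O(\Lambda\ell/r)$ nonzero terms. In each of them the test function is supported in a window of length $2r$, and the bracket does not depend on the eigenvalues within $2r$ of that window. Lemma 4.2 applies, and the two bounds above give $\Xi\prec\Lambda^C(\mathfrak tr)^\nu Z_+^{d-1}$.

Lemma 4.2 also applies to each term of $\Sigma_{r_1}$, with $\Xi\prec\Lambda^CZ_+^d$. Summing over the scales completes the proof. ∎

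**Corollary 4.4.** *The statement $\mathbf A(1/2)$ holds.*

*Proof.* Assume $\mathbf A(\nu)$. Let $\mathcal R$ be a window with $n=n_{\mathcal R}$ large, and let $Z=Z(g)$ with $g\in\mathcal C(\mathcal R)$. Take $Q=Z^{p-1}\bar Z^p$, $r_0=1/\mathfrak t$ and $r_1\sim\ell n^{-1/10}$.

The difference $|Z|^{2p}-\Sigma_{r_0}$ is a sum of $O(n)$ terms, each $O_\prec(Z_+^{2p-2})$. So Lemma 4.3 gives
$$\mathbf E|Z|^{2p}\prec\big(n+n^{2\nu-1/8}\big)\mathbf EZ_+^{2p-2}+n^{\nu-1/16}\,\mathbf EZ_+^{2p-1}.$$
Put $\mathfrak m=n^{1/2}+n^{\nu-1/20}$. Then $Z_+\lesssim|Z|+\mathfrak m$, so $\mathbf E|Z|^{2p}\prec\mathfrak m\,\mathbf E(|Z|+\mathfrak m)^{2p-1}$. By Hölder's inequality, $\mathbf E|Z|^{2p}\prec\mathfrak m^{2p}$ for every $p$.

Thus $\mathbf A(\nu)$ implies $\mathbf A(\max\{1/2,\nu-1/20\})$. Starting from $\mathbf A(1)$, ten iterations prove the claim. ∎

## 5. Computation of the covariance

Let $\Lambda=N^a$, $n_0=\Lambda^{C_0}$ and $n_1=\Lambda^{C_1}$. Exponents denoted by $C$ depend only on $P$. We first choose $C_0$ large compared with them, then $C_1$ large compared with $C_0$, and finally $a>0$ small depending on $C_1$ and $\theta$.

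We begin by removing the spectral edges. Note that
$$\operatorname{Tr}e^{-i(t+u)H}-N\hat\rho(t+u)=Z(e^{-iux}).$$
Decompose the test function by a smooth partition of unity. The part supported in $|x|\ge2-2T^{-3/5}$ contributes $O_\prec(T^{2/5})$. This follows from rigidity, using (4.3) if $t\le N$ and counting eigenvalues if $t\ge N$.

The rest of the spectrum is covered by $O(1)$ windows at each dyadic distance $\kappa$ from the edges. By Corollary 4.4, each of them contributes $O_\prec(\sqrt{T\kappa})$.

Let $g_b$ be $e^{-iu_bx}$ times a smooth cutoff that equals one for $|x|\le2-2/\Lambda$ and vanishes for $|x|\ge2-1/\Lambda$. Then $\|g_b^{(j)}\|_\infty\lesssim\Lambda^j$, and the preceding bounds give
$$Z(g_b)\prec\sqrt T,\qquad Z(e^{-iu_bx})-Z(g_b)\prec\sqrt{T/\Lambda}. \tag{5.1}$$

For $g\in\{g_1,\dots,g_P\}$ and $Q$ of degree $d<P$, we shall prove
$$\mathbf E\,Z(g)Q(\mathbf Z)=\sum_b\Big(\int g\bar g_b\,\sigma_t\Big)\mathbf E\,\bar\partial_bQ(\mathbf Z)+O\big(T^{(d+1)/2}/\Lambda\big). \tag{5.2}$$
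Here $\partial_b$ and $\bar\partial_b$ are the derivatives in $Z(g_b)$ and its conjugate. Identity (5.2) is Wick's recursion. Removing the cutoff changes $\int g\bar g_b\sigma_t$ by $O(T/\Lambda)$. So (5.2), (5.1) and (2.2) give $\mathbf EM=\langle M\rangle+O_\prec(\Lambda^{-1/2})$, which proves Proposition 3.1.

Apply Lemma 4.3 in the second setting, with $\nu=1/2$, $r_0=n_0/T$ and $r_1\sim\ell$. It gives
$$\mathbf E\,Z(g)Q(\mathbf Z)=\sum_l\mathbf E\,Z(g\chi_l)F_l+O_\prec\big(\Lambda^Cn_0^{-1/8}T^{(d+1)/2}\big),\qquad F_l:=Q(\mathbf Z)-Q(\mathbf Z-\mathbf Z_l), \tag{5.3}$$
where we have dropped the index $r_0$. This settles $d=0$, so assume $d\ge1$. The sum has $O(T/n_0)$ terms, and
$$|Z(g\chi_l)|+|\mathbf Z_l|\prec\sqrt{n_0},\qquad F_l\prec\sqrt{n_0}\,T^{(d-1)/2}.$$
We evaluate it separately for $\theta<1$, $\theta=1$ and $\theta>1$.

### 5.1. Times before the Heisenberg time

Let $\theta<1$. Then $T=t$, and $n_0t\le k$ on $\mathcal R$ if $a$ is small. Put $h=g\chi_l$ and $z=E+i/t$. Use Stokes' formula to move the integral in (4.9) to height $1/t$. By (4.4),
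$$Z(h)=\frac i{2\pi}\int h(E)e^{-itz}\widetilde S(z)\,dE+O_\prec(1).$$
In (4.5) take $\Psi=F_l$ and write $S^2+k^2=2S_0\widetilde S+\widetilde S^2$. We have $|\widetilde S|^2+|S'|+N\prec t^2+\Lambda^CN$. Using (4.7) for $\mathcal E$, we obtain
$$\mathbf EZ(h)F_l=-\frac i{2\pi\beta}\int\frac{h(E)e^{-itz}}{S_0(z)}\,\mathbf E D_zF_l\,dE+O_\prec\big(\Lambda^C\sqrt{n_0}\,T^{(d-1)/2}\big). \tag{5.4}$$

By the chain rule and (4.16),
$$D_zF_l=\sum_b\Big[\partial_bQ(\mathbf Z)\,D_zZ(g_b\omega_l)+\bar\partial_bQ(\mathbf Z)\,D_z\overline{Z(g_b\omega_l)}\Big]+O_\prec\Big(\Lambda^C\frac k{r_0}\sqrt{n_0}\,T^{(d-1)/2}\Big).$$
In the two remaining derivatives, (4.3) replaces the sum over eigenvalues by the integral against $k(x)\,dx/\pi$. The error is $O_\prec(t^2)$, and $t^2\le k/r_0$. Freezing $g_b\omega_lk$ at $x=E$ then costs $O_\prec(k/r_0)$, by partial integration.

Finally, $\int e^{itx}(z-x)^{-1}dx=-2\pi ie^{itz}$ and $\int e^{-itx}(z-x)^{-1}dx=0$. Therefore, for $E\in\operatorname{supp}h$,
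$$D_z\overline{Z(g_b\omega_l)}=2tk(E)\,\overline{g_b(E)}\,e^{itz}+O_\prec(k/r_0),\qquad D_zZ(g_b\omega_l)\prec k/r_0 .$$
Since $S_0(z)=-ik(E)(1+O(\Lambda/t))$, the main term in (5.4) is
$$\frac t{\pi\beta}\sum_b\Big(\int h\bar g_b\Big)\mathbf E\,\bar\partial_bQ .$$
After summing over $l$, the total error is $O_\prec(\Lambda^Cn_0^{-1/2}T^{(d+1)/2})$. As $\sigma_t=\frac t{\pi\beta}(1+O(t/k))$, this proves (5.2) for $\theta<1$.

### 5.2. Local sums and comparison with the Gaussian ensemble

Let $\theta\ge1$, so that $T=N^{1-o(1)}$. Expand $F_l$ to first order in $\mathbf Z_l$. The remainder contributes $O_\prec(\sqrt{n_0}\,T^{d/2})$ to (5.3). Since $tr_0\ge n_0$, repeated partial integration shows that the centring terms in $Z(g\chi_l)$ and $\mathbf Z_l$ are $O(N^{-D})$.

Now average (5.3) over the origin $x_0\in[0,r_0]$. This turns $\sum_l\chi_l(x)\omega_l(x')$ into $\varphi((x-x')/r_0)$, where $\varphi$ is smooth, compactly supported, and $\varphi(0)=1$. The main term of (5.3) becomes
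$$\sum_b\mathbf E\big[Y_b^+\,\partial_bQ+Y_b^-\,\bar\partial_bQ\big],\qquad Y_b^\pm:=\sum_{i,j}g(\lambda_i)g_b^\pm(\lambda_j)\,\varphi\Big(\frac{\lambda_i-\lambda_j}{r_0}\Big)e^{-it(\lambda_i\pm\lambda_j)}, \tag{5.5}$$
with $g_b^+=g_b$ and $g_b^-=\bar g_b$. It remains to replace $Y_b^+$ by zero and $Y_b^-$ by $\int g\bar g_b\sigma_t$. We need two lemmas.

For ordered configurations $x,y$, with gaps $\nabla_ix=x_{i+1}-x_i$, put
$$\mathfrak c(x,y):=\sum_i\Big(\frac{\nabla_ix-\nabla_iy}{\nabla_ix+\nabla_iy}\Big)^2 .$$

**Lemma 5.1.** *If $\mu(\mathcal A)\ge1/2$, then $\inf_{y\in\mathcal A}\mathfrak c(\lambda,y)\prec1$.*

*Proof.* Write $\mu=e^{-\mathcal H}dx$ on the convex set of ordered configurations. Every term of $\mathcal H$ is convex. Keeping only the nearest neighbour terms, we get
$$\mathcal H(x)+\mathcal H(y)-2\mathcal H\Big(\frac{x+y}2\Big)\ge\beta\sum_i\log\frac{(\nabla_ix+\nabla_iy)^2}{4\,\nabla_ix\,\nabla_iy}\ge\mathfrak c(x,y).$$
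Let $\mathcal B=\{x:\inf_{y\in\mathcal A}\mathfrak c(x,y)\ge N^\xi\}$. Apply the Prékopa–Leindler inequality to $\mathbf 1_{\mathcal A}e^{-\mathcal H}$, $\mathbf 1_{\mathcal B}e^{-\mathcal H}$ and $e^{-\mathcal H-N^\xi/2}$. It gives $\mu(\mathcal A)\mu(\mathcal B)\le e^{-N^\xi}$. Since $\mathbf P(\lambda\in\mathcal B)\le\|f\|_{L^2(\mu)}\mu(\mathcal B)^{1/2}$, Lemma 4.1 completes the proof. ∎

The second lemma is the classical bulk limit of the Gaussian ensembles, with its error term retained. Let $R_m^N$ be the $m$-point correlation function of $\mu$, and let $R_m$ be that of the sine process of class $\beta$ with unit density.

**Lemma 5.2.** *Let $m\le4$ and $1\le L\le N^{1/10}$. For $|E|\le2-1/L$ and $|v_1|,\dots,|v_m|\le L$,*
$$(N\rho(E))^{-m}R_m^N\Big(E+\frac{v_1}{N\rho(E)},\dots,E+\frac{v_m}{N\rho(E)}\Big)=R_m(v_1,\dots,v_m)+O(L^CN^{-1/2}).$$
*The functions $R_m$ are bounded. If their arguments form two groups at distance $D\ge1$, they factorise up to an error $O(1/D)$.*

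*Proof.* Let $\psi_n$ be the orthonormal Hermite functions for the weight $e^{-Nx^2/2}$. We use the formulas of [19, Chapters 6 and 7]. For $\beta=2$, the function $R_m^N$ is the determinant of the kernel
$$\mathcal K(x,y)=\frac{\psi_N(x)\psi_{N-1}(y)-\psi_{N-1}(x)\psi_N(y)}{x-y}.$$
For $\beta=1$ it is a Pfaffian. Its entries are, up to signs, $\mathcal K_1(x,y)$, $\partial_y\mathcal K_1(x,y)$ and $\int_y^x\mathcal K_1(v,y)\,dv-\frac12\operatorname{sgn}(x-y)$, where
$$\mathcal K_1(x,y)=\mathcal K(x,y)+\frac N4\psi_{N-1}(x)\,(\operatorname{sgn}*\psi_N)(y)+\mathbf 1_{N\text{ odd}}\frac{\psi_{N-1}(x)}{\int\psi_{N-1}} .$$
The Plancherel–Rotach asymptotics [23] state that for $x=2\cos\phi$ and $j=0,1$,
$$\psi_{N-j}(x)=(\pi\sin\phi)^{-1/2}\cos\Big(\pi N\int_x^2\rho+\big(\tfrac12-j\big)\phi-\frac\pi4\Big)+O(L^C/N).$$
This holds uniformly for $|\Re x|\le2-1/(2L)$ and $|\Im x|\lesssim1/N$. By Cauchy's estimates, the rescaled kernel $\mathcal K$ agrees with $\sin(\pi v)/(\pi v)$ up to $O(L^C/N)$, and so does its derivative.

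We also have the standard bounds $\|\operatorname{sgn}*\psi_N\|_\infty\lesssim N^{-1/2}$ and, for odd $N$, $\int\psi_{N-1}\sim N^{-1/2}$. So the additional terms in $\mathcal K_1$ contribute $O(L^CN^{-1/2})$ after rescaling.

All entries of the limiting kernels are $O(1/(1+|v|))$. This gives the boundedness and the factorisation. ∎

### 5.3. Times comparable to the Heisenberg time

Let $\theta=1$, so that $t=N^{1+o(1)}$. Partition $\{|x|\le2-1/(2\Lambda)\}$ into intervals $J$ of length $\sim n_1/N$, with centres $E_J$. Let $Y^\pm_{b,J}$ be the part of $Y_b^\pm$ in which the $i$-th point lies in $J$.

We first work under $\mu$. By Lemma 5.2, the first two moments of $Y_{b,J}^\pm$ may be computed, up to $O(n_1^CN^{-1/2})$, for the sine process of density $N\rho(E_J)$, with $g$ and $g_b$ frozen at $E_J$.

By the definition of $K_\beta$, the Fourier transform of $\delta(v)+R_2(0,v)-1$, with kernel $e^{-2\pi i\xi v}$, is $K_\beta(|\xi|)$. Since $K_\beta$ is Lipschitz and $\varphi(0)=1$, this gives
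$$\mathbf E^\mu Y_{b,J}^-=|J|\,\big[(g\bar g_b\sigma_t)(E_J)+O_\prec(N/n_0)\big].$$
For $Y_{b,J}^+$, stationarity produces the factor $\int_Je^{-2itx}dx=O(1/t)$. Hence $\mathbf E^\mu Y_{b,J}^+\prec n_0$. Boundedness and factorisation of the $R_m$ give
$$\mathbf{Var}^\mu\,Y_{b,J}^\pm\prec n_0^3n_1 .$$

Sum over the $O(N/n_1)$ intervals and use Markov's inequality. For $1\ll C_0\ll C_1$ we obtain a set $\mathcal A$ of rigid configurations, with $\mu(\mathcal A)\ge1/2$, on which for every $b$
$$\Big|Y_b^--\int g\bar g_b\sigma_t\Big|+\sum_J|Y_{b,J}^+|\le N\Lambda^{-2}. \tag{5.6}$$

By Lemma 5.1 there is $y\in\mathcal A$ with $\mathfrak c(\lambda,y)\prec1$. Put $v_i=\lambda_i-y_i$. For the indices under consideration, rigidity and Cauchy–Schwarz give
$$|v_i|\prec\Lambda/N,\qquad \sum_i|v_{i+1}-v_i|\prec\Lambda N^{-1/2}.$$
Let $o_J$ be the oscillation of $v_i$ over the indices for which $y_i$ is within $n_1/N$ of $J$, and let $v_J$ be one of these values. Then $\sum_Jo_J\prec\Lambda N^{-1/2}$.

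Consider a summand of $Y_b^\pm$ with $y_i\in J$. Up to an error $O_\prec(No_J+\Lambda^2/N)$, passing from $y$ to $\lambda$ leaves a summand of $Y_b^-$ unchanged and multiplies a summand of $Y_b^+$ by $e^{-2itv_J}$. Each $J$ has $O_\prec(n_0n_1)$ such summands. The total error is therefore $O_\prec(\Lambda^2n_0n_1\sqrt N)$.

Since (5.6) controls the sum of the moduli $|Y_{b,J}^+|$, the phases $e^{-2itv_J}$ do not matter. We conclude that
$$\Big|Y_b^-(\lambda)-\int g\bar g_b\sigma_t\Big|+|Y_b^+(\lambda)|\prec N\Lambda^{-2}.$$
Together with (5.5) and (5.1), this proves (5.2) for $\theta=1$.

### 5.4. Times on the plateau

Let $\theta>1$, possibly infinite. Fix $0<\eta<1/4$ with $t\ge N^{1+2\eta}$, and put $\mathfrak d=N^{-1-\eta}$.

By Lemma 5.2, the $\mu$-expected number of gaps shorter than $12\mathfrak d$ in the region $|x|\le2-1/(2\Lambda)$ is $O(N^{1-\eta})$. Apply Lemma 5.1 to the set of rigid configurations with $O(N^{1-\eta})$ such gaps. If $\mathfrak c(\lambda,y)\prec1$, then all but $O_\prec(1)$ gaps of $\lambda$ are within a factor two of those of $y$. So only $O_\prec(N^{1-\eta})$ eigenvalues in $\mathcal R$ have a neighbour within $6\mathfrak d$.

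The diagonal part of $Y_b^-$ is, by (4.3) and $K_\beta(x)=1+O(x^{-2})$,
$$\sum_i(g\bar g_b)(\lambda_i)=N\int g\bar g_b\,\rho+O_\prec(\Lambda)=\int g\bar g_b\,\sigma_t+O_\prec(N^{1-\eta}).$$
Into every other summand of $Y_b^\pm$ insert the factor
$$\Theta_i:=\prod_{l\ne i}\big(1-\omega((\lambda_i-\lambda_l)/\mathfrak d)\big).$$
This changes $Y_b^\pm$ by $O_\prec(n_0N^{1-\eta})$.

The phase of each of these summands has $\lambda_i$-derivative $-t$ or $-2t$. In (5.5), integrate by parts once in $\lambda_i$ against the symmetrised density. This gains a factor $1/t$. On the support of $\Theta_i$, rigidity and (4.2) bound the logarithmic derivative of the density:
$$\beta\sum_{l\ne i}\frac1{\lambda_i-\lambda_l}-\frac{\beta N\lambda_i}2+\partial_i\log f\prec N^{1+\eta}.$$
The derivatives of $\Theta_i$ and of the test functions obey the same bound. A derivative of $\partial_bQ$ or $\bar\partial_bQ$ is $O_\prec(tN^{(d-2)/2})$. After division by $t$, all these terms are polynomially bounded, whatever the size of $t$.

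There are $O_\prec(Nn_0)$ nonzero summands. Their total contribution to (5.5) is therefore
$$O_\prec\big(n_0(N^{-\eta}+N^{-1/2})N^{(d+1)/2}\big).$$
For small $a$ this proves (5.2) for $\theta>1$. The proof of Proposition 3.1 is complete. ∎
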